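\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\Q}{\mathsf Q}
\newcommand{\bad}{\operatorname{bad}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Expansion of the Critical Temperature for the Spin $O(N)$ Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

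\begin{abstract}
We prove that the critical temperature of the nearest-neighbour spin $O(N)$ model on $\Z^d$ has an asymptotic expansion to all orders in $1/(2d)$, for every $N\geq1$. This includes the Ising, XY and Heisenberg models. The coefficients are rational, they agree with those obtained formally from the high-temperature series, and we compute the first two corrections to mean-field theory.
\end{abstract}

\section{Introduction}

\subsection{Motivation}
\emph{At which temperature does a lattice ferromagnet order?} On $\Z^d$ with $d\geq3$ no exact formula is known. In 1964 Fisher and Gaunt \cite{FG64} proposed to expand the answer in the reciprocal of the coordination number $\Omega=2d$. For the Ising model they found
\begin{equation}\label{eq:FG}
 \frac{T_c}{T_c^{\mathrm{mean\ field}}}=1-\frac1\Omega-\frac{4}{3\Omega^2}-\frac{13}{3\Omega^3}-\frac{979}{45\Omega^4}-\cdots,
\end{equation}
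and Gerber and Fisher \cite{GF74} extended the calculation to spins with $N$ components. Both derivations are formal. They extrapolate the high-temperature series term by term and give no bound on the error.

Expansions of this kind have since been proved to all orders for self-avoiding walk \cite{HaS95} and for bond percolation \cite{HoS05}. Dickson and Heydenreich \cite{DH23} obtained the first terms for continuum percolation. These proofs all rest on the lace expansion. For spin models the corresponding problem has, to our knowledge, remained open, and for $N\geq3$ we know of no convergent lace expansion. In this paper we prove the expansion to all orders and for all $N$.

\subsection{The Model}
Let $\Lambda=(\Z/L\Z)^d$ with $L$ even, and write $|x|$ for the graph distance from $x$ to the origin. Each site carries a spin $S_x=(S_x^1,\dots,S_x^N)$ on the sphere of radius $\sqrt N$ in $\R^N$. For $J,h\geq0$, the \emph{spin $O(N)$ model} $\av{\cdot}_{J,h}$ has density proportional to $e^{-H}$ with respect to the product of the uniform measures, where
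\[
 -H=\frac J\Omega\sum_{\{x,y\}:\,x\sim y}S_x\cdot S_y+h\sum_xS_x^1 .
\]
In this normalisation mean-field theory places the transition at $J=1$, and the left side of \eqref{eq:FG} is $1/J_c$. The two-point function, the long-range order parameter and the spontaneous magnetisation are
\[
 G_L(x)=\av{S_0^1S_x^1}_{J,0},\qquad m_L^2=\frac1{|\Lambda|}\sum_xG_L(x),\qquad
 m^*=\lim_{h\downarrow0}\limsup_{L\to\infty}\av{S_0^1}_{J,h}.
\]
We call $J$ \emph{disordered} if $m^*=0$ and $G_L$ decays exponentially, uniformly in large $L$. We call $J$ \emph{ordered} if $\liminf_Lm_L^2>0$, which implies $m^*>0$ \cite{Gri66}. We do not assume that the transition is sharp or that the model is monotone in $J$, so we work with two critical points:
\[
 J_c^-=\sup\{J_0:\text{every }J\leq J_0\text{ is disordered}\},\qquad
 J_c^+=\inf\{J_0:\text{every }J\geq J_0\text{ is ordered}\}.
\]
The critical points defined through the magnetisation, the susceptibility, the correlation length or long-range order all lie in $[J_c^-,J_c^+]$.

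The mean-field bound of Aizenman and Simon \cite{AS80} gives disorder for $J<1$. The infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS76} gives
\begin{equation}\label{eq:FSS}
 J_c^+\leq W=1+\frac1\Omega+\frac3{\Omega^2}+O(\Omega^{-3}),
\end{equation}
where $W$ is the Green function of simple random walk at the origin. These two results identify the leading term; see also \cite{KS89,BC03}. For $N=1$, Fisher's comparison with self-avoiding walk \cite{Fis67} matches \eqref{eq:FSS} to order $\Omega^{-1}$, but not to order $\Omega^{-2}$.

\subsection{Results}

\begin{theorem}\label{thm:main}
Let $N\geq1$. There are rational numbers $a_j=a_j(N)$, $j\geq1$, such that for every $M\geq1$, as $d\to\infty$,
\begin{equation}\label{eq:main}
 \frac1{J_c^\pm}=1-\sum_{j=1}^M\frac{a_j}{\Omega^j}+O\!\left(\frac1{\Omega^{M+1}}\right).
\end{equation}
The first two are $a_1=1$ and $a_2=1+\frac N{N+2}$.
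\end{theorem}

The proof gives bounds in both phases. Define $J_M$ by $1/J_M=1-\sum_{j\leq M}a_j\Omega^{-j}$.

\begin{theorem}\label{thm:phases}
Let $N\geq1$ and $M\geq2$. There are constants $c,C>0$ such that the following hold for all large $d$.
\begin{enumerate}
\item[(i)] If $J\leq J_M-Cd^{-M-1}$, then $m^*=0$, and for all large $L$ and all $x\in\Lambda$,
\[
 G_L(x)\leq\exp\big\{-c\,(J_M-J)\,(|x|-4d^{M+3})\big\}.
\]
\item[(ii)] If $J\geq J_M+Cd^{-M-1}$, then $\liminf_Lm_L^2\geq c\,(1-J_M/J)$.
\end{enumerate}
\end{theorem}

The calculations in \cite{FG64,GF74} locate the singularity of the susceptibility from its high-temperature series, one power of $1/\Omega$ at a time. Our last theorem shows that this yields the true coefficients. Let $\chi_n$ be the coefficient of $J^n$ in the Taylor series of $\sum_xG_L(x)$. For large $L$ it does not depend on $L$, and it is a polynomial in $1/\Omega$ with constant term $1$.

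\begin{theorem}\label{thm:series}
For each $j\geq1$, the coefficient of $\Omega^{-j}$ in $\chi_{n+1}/\chi_n$ converges to $-a_j$ as $n\to\infty$.
\end{theorem}

\begin{remark}
We compute only $a_1$ and $a_2$ here. The later coefficients in \eqref{eq:FG} rely on the graph enumeration of \cite{FG64}, which we have not repeated. \hfill$\diamond$
\end{remark}

\subsection{Applications}
For unit spins with coupling $\beta$ on each edge we have $\beta=NJ/\Omega$. Taking $M=2$ gives the following.

\begin{corollary}
As $d\to\infty$, up to errors $O(\Omega^{-4})$,
\[
 \beta_c^{\mathrm{Ising}}=\frac1\Omega+\frac1{\Omega^2}+\frac7{3\Omega^3},\qquad
 \beta_c^{\mathrm{XY}}=\frac2\Omega+\frac2{\Omega^2}+\frac5{\Omega^3},\qquad
 \beta_c^{\mathrm{Heisenberg}}=\frac3\Omega+\frac3{\Omega^2}+\frac{39}{5\Omega^3}.
\]
\end{corollary}

The two critical points have the same expansion, and $a_2(N)$ increases strictly to $2$. This has two further consequences.

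\begin{corollary}
For every $N$ and $M$ we have $J_c^+-J_c^-=O(d^{-M})$. If $N<N'$, then $J_c^+(N)<J_c^-(N')\leq J_c^+(N')<W$ for all large $d$.
\end{corollary}

\subsection{Discussion}
Like Dickson and Heydenreich \cite{DH23}, we expand a critical point in terms of short loops, and our argument resembles theirs in outline. They characterise the critical intensity as the root of a scalar equation, evaluate the short loops in that equation by matching upper and lower bounds, and use an infrared bound to show that long loops are no larger than a random walk return probability \cite[Lemma~2.4]{DH23}. Here the scalar equation is \eqref{eq:critical}, the matching bounds are Proposition~\ref{prop:main}, and the infrared estimate is Lemma~\ref{lem:IR}.

Their equation comes from the lace expansion and the BK inequality. Related expansions exist for the Ising model \cite{Sak07} and for weakly coupled $|\varphi|^4$ models with one or two components \cite{BHH21}, and a recent alternative covers spread-out Ising and XY models \cite{DMPS26}. These methods use correlation inequalities that are not available for general $N$. We start instead from the random walk representation of Symanzik \cite{Sym69} and Brydges, Fr\"ohlich and Spencer \cite{BFS82}, in which a walk interacts with a gas of loops. We compare it with a walk of finite memory, a device used for self-avoiding walk in \cite{Kes64,HaS95}.

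The main difficulty is the sign of the effect of long loops. A long loop repels the walk. It also repels the short loops near the walk, and this helps the walk. We show that the first effect wins, up to an error smaller than any given power of $1/d$. To do so we transfer Gaussian domination to the system in which the walk is present, and deduce that the density of long loops next to the walk is controlled by their density on it. This step replaces the missing correlation inequality. Infrared bounds were used earlier to justify low-temperature expansions \cite{BFLLS81} and mean-field approximations \cite{BC03}. Long loops are related to long-range order in \cite{QT23}.

We do not prove that $J_c^-=J_c^+$ (for the Ising model see \cite{ABF87}), and we obtain no critical exponents. Our constants depend on $M$ and $N$, so we make no claim about the summability of the series.

\section{Preliminaries}

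Fix $N\geq1$ and $M\geq2$, and put
\begin{equation}\label{eq:param}
 s=\frac1\Omega,\qquad t=Js,\qquad \eps=d^{-M-1},\qquad R=d^{M+3},\qquad K=8M+24,\qquad \tau=4K.
\end{equation}
Constants $c,C$ depend only on $M$ and $N$. We take $d$ large, and then $L$ large depending on $d$. Unless stated otherwise, $J\in[\frac12,2]$ and $0\leq h\leq\eps$. We write $B(x,r)$ for the ball in graph distance.

Let $D(x,y)=s\,\mathbf 1_{\{x\sim y\}}$, with Fourier transform $\hat D(\xi)=d^{-1}\sum_i\cos\xi_i$. If a walk has zero net displacement in a coordinate, it uses that coordinate an even number of times. Hence, for fixed $j$,
\begin{equation}\label{eq:Dj}
 \max_{x,y}D^j(x,y)\leq C_jd^{-j/2}.
\end{equation}

\paragraph{Gaussian Domination}
The following result holds for all $J>0$ and $h\geq0$, since the field can be absorbed into the single-site measure.

\begin{theorem}[\cite{FSS76}]\label{thm:GD}
If $f\colon\Lambda\to\R$ has sum zero, then
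\[
 \Big\langle\exp\Big(\sum_xf_xS_x^1\Big)\Big\rangle_{J,h}\leq\exp\Big(\frac1{2J}\big(f,(1-D)^{-1}f\big)\Big).
\]
\end{theorem}

We shall measure long loops through the smoothed field
\[
 \psi_x=\sum_yD^{K/2}(x,y)S_y^1 .
\]

\begin{lemma}\label{lem:IR}
If $J\in[\frac12,2]$, then $\av{\psi_0^2}_{J,0}\leq m_L^2+\eps$. If $J\geq2$, then $\liminf_Lm_L^2\geq\frac14$.
\end{lemma}

\begin{proof}
Expanding Theorem~\ref{thm:GD} to second order gives $\hat G_L(\xi)\leq J^{-1}(1-\hat D(\xi))^{-1}$ for $\xi\neq0$. Therefore, as $L\to\infty$,
\[
 \av{(D^jS^1)_0^2}_{J,0}\leq m_L^2+\frac{I_j+o(1)}J,\qquad I_j=\int_{[-\pi,\pi]^d}\frac{\hat D(\xi)^{2j}}{1-\hat D(\xi)}\,\frac{d\xi}{(2\pi)^d}.
\]
A standard random walk estimate \cite[Proposition~5.5]{HH17} states that $I_j\leq C_jd^{-j}$. For the first claim take $j=K/2$. For the second take $j=0$; then the left side equals $1$ and $I_0=1+I_1\leq\frac32$.
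\end{proof}

\paragraph{The Loop Representation}
For $k\in\N_0$, let $\rho_k$ be the law of the first $N$ coordinates of a uniform point on the sphere of radius $\sqrt N$ in $\R^{N+2k}$. Put
\[
 g(n)=\prod_{i=0}^{n-1}\frac N{N+2i}.
\]
The odd moments of $\rho_k$ vanish. Its moments of degree $2n$ are those of a standard Gaussian vector in $\R^N$, multiplied by $g(k+n)/g(k)$. For a function $k\colon\Lambda\to\N_0$ define
\[
 Z(k)=\prod_xg(k_x)\int e^{-H}\prod_x\rho_{k_x}(dS_x),
\]
and let $\av{\cdot}_k$ be the associated normalised expectation. Thus $\av{\cdot}_0=\av{\cdot}_{J,h}$, and $|S_x|\leq\sqrt N$ under every $\av{\cdot}_k$.

For a nearest-neighbour walk $\omega$ with $|\omega|$ steps, $n_x(\omega)$ is the number of its visits to $x$, both endpoints included. A \emph{strand} is one of the following two objects.
\begin{itemize}
\item A \emph{loop} is a rooted, oriented closed walk $\ell$ with $|\ell|\geq2$. Its weight is $\lambda(\ell)=\frac N{2|\ell|}t^{|\ell|}$. Its two endpoints count as a single visit.
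\item An \emph{arc} is any walk $\omega$, with $|\omega|\geq0$. Its weight is $\lambda(\omega)=\frac{h^2}2t^{|\omega|}$.
\end{itemize}
A configuration $\cL$ is a sequence of $j\geq0$ strands. Its weight $\lambda(\cL)$ is $1/j!$ times the product of their weights, and $n(\cL)$ is the sum of their visit counts. The next lemma is a form of the representation in \cite{Sym69,BFS82}. It holds for all $J,h\geq0$.

\begin{lemma}\label{lem:rep}
For all $k$ and all sites $x_1,\dots,x_r$,
\begin{align}
 Z(k)&=\sum_{\cL}\lambda(\cL)\prod_xg\big(k_x+n_x(\cL)\big),\label{eq:Z}\\
 \av{S_{x_1}^1\cdots S_{x_r}^1}_k&=\sum_{(\omega_i)}h^{\#\text{\rm free ends}}\prod_it^{|\omega_i|}\;\frac{Z\big(k+\sum_in(\omega_i)\big)}{Z(k)}.\label{eq:corr}
\end{align}
The last sum runs over all ways to pair some of the indices $1,\dots,r$, to join each pair by a walk, and to start a walk with a free end at each unpaired index.
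\end{lemma}

\begin{proof}
Expand $e^{-H}$ and integrate each monomial. If the monomial has degree $2n_x$ in $S_x$, its integral is that for independent standard Gaussian spins, multiplied by $\prod_xg(k_x+n_x)/g(k_x)$. Wick's rule arranges the Gaussian terms into loops, arcs and walks attached to the $x_i$, with the stated weights. All terms are non-negative, and the series converge because the spins are bounded.
\end{proof}

Since $g$ is non-increasing, \eqref{eq:Z} shows that
\begin{equation}\label{eq:mono}
 Z(k')\leq Z(k)\qquad\text{whenever }k'\geq k.
\end{equation}
Let $P_k$ and $E_k$ refer to the probability measure on configurations obtained by normalising \eqref{eq:Z}.

\paragraph{Short Loops}
A loop is \emph{short} if it has fewer than $K$ steps. All other strands, including all arcs, are \emph{long}. Define $F(k)$ by
\[
 e^{F(k)}=\sum_{\cL\text{ of short loops}}\lambda(\cL)\prod_xg\big(k_x+n_x(\cL)\big).
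\]

\begin{lemma}\label{lem:cluster}
There is an expansion $F(k)=\sum_x\log g(k_x)+\sum_{\cC}\phi_k(\cC)$ with the following properties. Each cluster $\cC$ has a length $|\cC|\geq2$ and a connected vertex set with at most $|\cC|$ sites. The term $\phi_k(\cC)$ is a rational multiple of $t^{|\cC|}$ that depends on $k$ only through its values on $\cC$. Moreover $|\phi_k(\cC)|\leq\bar\phi(\cC)$ for a translation invariant function $\bar\phi$ that does not depend on $k$ and satisfies
\begin{equation}\label{eq:cluster}
 \sum_{\cC\ni x}\bar\phi(\cC)\,d^{|\cC|/4}\leq Cd^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Split $\cL$ into components, joining loops that share a site. This writes $e^{F(k)}/\prod_xg(k_x)$ as the partition function of a gas of disjoint polymers $(V,j)$. The activity of $(V,j)$ is the sum of $\lambda(\cL)\prod_{x}g(k_x+n_x(\cL))/g(k_x)$ over connected configurations with vertex set $V$ and total length $j$. It is at most the corresponding sum $\bar\zeta(V,j)$ of $\lambda(\cL)$ alone.

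Put $\lambda'(\ell)=\lambda(\ell)(ed^{1/4})^{|\ell|}$. By \eqref{eq:Dj},
\[
 \eta:=\sum_{\ell\ni x\text{ short}}\lambda'(\ell)e^{|\ell|}\leq\frac N2\sum_{j=2}^{K-1}\big(e^2d^{1/4}J\big)^jD^j(x,x)\leq Cd^{-1/2}.
\]
Let $f_i$ be the total $\lambda'$-weight of the configurations, including the empty one, that can be explored from $x$ in $i$ generations of intersecting loops. Then $f_0=1$ and $f_{i+1}\leq\exp(\sum_{\ell\ni x}\lambda'(\ell)f_i^{|\ell|})$. By induction $f_i\leq e^\eta$ for all $i$, and so
\begin{equation}\label{eq:KP}
 \sum_{(V,j):\,V\ni x}\bar\zeta(V,j)\,d^{j/4}e^{|V|}\leq e^\eta-1\leq Cd^{-1/2}.
\end{equation}

We now use the cluster expansion \cite{KP86,Uel04} in the following form. Suppose that $\sum_{V\ni x}|\zeta|\,e^{|V|}\leq\eta'\leq1$ for all $x$, where $\zeta$ denotes the activities. Then the logarithm of the partition function is the sum, over tuples of polymers with connected intersection graph, of a rational Ursell coefficient times the product of the activities. The absolute values of the terms covering a given site sum to at most $\eta'$.

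We take these tuples as clusters, with $|\cC|$ the total length, and let $\bar\phi$ be the absolute value of the term formed with $\bar\zeta$. The bound applied to the activities $\bar\zeta(V,j)d^{j/4}$ is \eqref{eq:cluster}.
\end{proof}

\begin{definition}
For finitely supported $k$, the \emph{local action} is
\[
 U(k)=\sum_x\log g(k_x)+\sum_{|\cC|<K}\big(\phi_k(\cC)-\phi_0(\cC)\big).
\]
\end{definition}

The function $U$ has finite range, so it is also defined on $\Z^d$. By \eqref{eq:cluster},
\begin{equation}\label{eq:FU}
 |F(k)-F(0)-U(k)|\leq\eps\,|\operatorname{supp}k|.
\end{equation}
Write $\mathbf 1_x$ for the indicator of the site $x$. The increment $U(k+\mathbf 1_x)-U(k)$ depends only on the values of $k$ in $B(x,K)$, and uniformly in $k$,
\begin{equation}\label{eq:incr}
 U(k+\mathbf 1_x)-U(k)=\log\frac N{N+2k_x}+O(d^{-1/2}).
\end{equation}
Suppose that $k$ and $x$ are fixed and involve only the first $d_0$ coordinates. Then the error term in \eqref{eq:incr} equals $s$ times a polynomial in $(J,s)$ with rational coefficients that do not depend on $d$. Indeed, a cluster of length $j\geq2$ has weight proportional to $(Js)^j$ and uses at most $j/2$ of the other coordinates. Its orbit under signed permutations of those coordinates has a size that is polynomial in $d$, of degree at most $j/2$.

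\paragraph{A Walk with Finite Memory}
For a walk $\omega$ with at most $\tau$ steps, let
\[
 u(\omega)=\exp\big\{U(n(\omega))-U(n(\omega^-))\big\},
\]
where $\omega^-$ is $\omega$ without its last vertex. Write $u_0$ for the value on the walk with no steps. For a general walk put
\[
 w(\omega)=\prod_{j=0}^{|\omega|}u\big(\omega[(j-\tau)\vee0,\,j]\big).
\]
Call a time $j$ \emph{bad} if $|\omega_j-\omega_i|\leq K$ for some $i<j-\tau$, and let $\bad(\omega)$ be the number of bad times.

\begin{lemma}\label{lem:memory}
We have $U\big(n(\omega)\wedge(\tau+1)\big)\leq\log w(\omega)+C\bad(\omega)$. If $\bad(\omega)=0$, then $U(n(\omega))=\log w(\omega)$.
\end{lemma}

\begin{proof}
Add the visits of $\omega$ one at a time. If $j$ is not bad, then every earlier visit to $B(\omega_j,K)$ took place during $[j-\tau,j]$. The cap $\tau+1$ has no effect in that ball, and the increment of $U$ equals the logarithm of the $j$th factor of $w$. If $j$ is bad, then by \eqref{eq:incr} the increment is at most $1$, while the logarithm of the factor is at least $-C$.
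\end{proof}

A \emph{state} is a walk with fewer than $\tau$ steps, up to symmetries of $\Z^d$. The set of states is finite and does not depend on $d$. Appending a step to a state $\sigma$ gives a walk $\omega$, whose last $|\omega|\wedge(\tau-1)$ steps form a new state $\sigma'$. Let $\Q(\sigma,\sigma')$ be the sum of $s\,u(\omega)$ over the steps leading from $\sigma$ to $\sigma'$. If $o$ is the state with no steps, then summing over walks from the origin gives
\begin{equation}\label{eq:transfer}
 \sum_{|\omega|=n}s^nw(\omega)=u_0\,(\Q^n\mathbf 1)(o).
\end{equation}

Suppose that $\sigma$ uses $i$ coordinates. The $\Omega-2i$ steps in unused coordinates are equivalent and reach an unvisited site. Together they contribute $(1-2is)e^{sp(J,s)}$ for a rational polynomial $p$. Each of the other $2i$ steps contributes a rational multiple of $se^{sp'(J,s)}$, for another such polynomial $p'$. Hence $\Q=\Q(J,s)$ extends to an entire function of $(J,s)$, and its Taylor coefficients in $s$ are rational polynomials in $J$.

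At $s=0$ it is the stochastic matrix $\Q_0$ that appends a step in an unused coordinate. The matrix $\Q_0^\tau$ has rank one, so $\Q_0$ has the simple eigenvalue $1$ and all its other eigenvalues are $0$. For complex $|J|\leq3$ and small $|s|$, the matrix $\Q$ therefore has a simple eigenvalue $\nu(J,s)=1+O(s)$ with a right eigenvector $v=\mathbf 1+O(s)$, both analytic. Put $\mu=J\nu(J,s)$. By the implicit function theorem, the \emph{critical equation}
\begin{equation}\label{eq:critical}
 J\,\nu(J,s)=1
\end{equation}
has an analytic solution $J_*(s)=1+O(s)$ with rational Taylor coefficients. For real $J\in[\frac12,2]$,
\begin{equation}\label{eq:slope}
 \partial_J\log\mu=J^{-1}+O(s)\geq\tfrac13 .
\end{equation}

\begin{lemma}\label{lem:sum}
For every constant $\theta>0$ and all large $d$, the sums over $R$-step walks from a given site satisfy
\[
 \sum_{\bad(\omega)=0}t^Rw(\omega)\geq\tfrac12\mu^R,\qquad \sum_\omega t^Rw(\omega)e^{\theta\bad(\omega)}\leq2\mu^R.
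\]
\end{lemma}

\begin{proof}
Let $\mathbb P$ be the law of the walk which, in state $\sigma$, takes a given step with probability $s\,u\,v(\sigma')/(\nu v(\sigma))$. These probabilities are at most $2s$, and $t^Rw(\omega)=(1+o(1))\mu^R\,\mathbb P(\omega)$.

Given the walk up to time $j-\tau$, at most $CRd^K$ positions of $\omega_j$ make $j$ bad. By \eqref{eq:Dj} each has conditional probability at most $Cd^{-2K}$. Split the times into residue classes modulo $\tau$. H\"older's inequality gives
\[
 \mathbb E\,e^{\theta\bad}\leq\big(1+Ce^{\tau\theta}Rd^{-K}\big)^R=1+o(1),
\]
since $R^2d^{-K}\to0$. In particular $\mathbb P(\bad=0)=1-o(1)$.
\end{proof}

\section{Walk Weights}

By \eqref{eq:corr}, a walk $\omega$ enters the two-point function with weight $t^{|\omega|}Z(n(\omega))/Z(0)$. The following proposition compares this ratio with the local action.

\begin{prop}\label{prop:main}
Let $k\colon\Lambda\to\N_0$ have support $A$. If $h=0$, then
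\begin{equation}\label{eq:lower}
 \log\frac{Z(k)}{Z(0)}\geq U(k)-C\,(m_L^2+\eps)\sum_xk_x.
\end{equation}
If $0\leq h\leq\eps$, $k\leq\tau+1$, and every ball of radius $K$ contains at most $R+1$ points of $A$, then
\begin{equation}\label{eq:upper}
 \log\frac{Z(k)}{Z(0)}\leq U(k)+C\eps|A|.
\end{equation}
\end{prop}

The upper bound makes no assumption on the phase, and it holds however large $A$ is. We prove the proposition in Sections~\ref{sec:long}--\ref{sec:upper}, after deducing the main results from it.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:phases}]
We first prove Theorem~\ref{thm:phases} with $J_*=J_*(s)$ in place of $J_M$. For $J\geq2$ it follows from Lemma~\ref{lem:IR}. For $J\leq\frac12$, \eqref{eq:corr} and \eqref{eq:mono} give $G_L(x)\leq2^{1-|x|}$ and $\av{S_0^1}_{J,h}\leq2h$. So let $J\in[\frac12,2]$.

\smallskip\noindent\emph{The ordered phase.}
Take $h=0$. In \eqref{eq:corr} keep only the $R$-step walks without bad times. Since $G_L\leq1$, the bound \eqref{eq:lower} and Lemmas~\ref{lem:memory} and~\ref{lem:sum} give
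\[
 (2R+1)^d\geq\sum_{|x|\leq R}G_L(x)\geq\tfrac12\mu^R\exp\big\{-CR(m_L^2+\eps)\big\}.
\]
We have $d\log(2R+1)\leq d^2=\eps R$, and hence $\log\mu\leq C(m_L^2+\eps)$. By \eqref{eq:slope}, $m_L^2\geq c(J-J_*)$ whenever $J-J_*$ exceeds a sufficiently large multiple of $\eps$. This proves (ii).

\smallskip\noindent\emph{The disordered phase.}
Let $j\geq1$, and consider the walks $\omega$ from the origin that reach distance $4Rj$. Let $\Sigma_j$ be the sum of $t^{|\omega|}Z(n(\omega))/Z(0)$ over these walks, in either of two versions: the walk ends at a prescribed site $x$, or its end is free and carries a factor $h$. We claim that in both versions
\begin{equation}\label{eq:Sigma}
 \Sigma_j\leq\exp\big\{jR(\log\mu+C\eps)\big\}.
\end{equation}

Put $t_1=0$ and $x_1=0$. Let $t_{i+1}$ be the first time at which $\omega$ is at distance $4R$ from the set $\{x_1,\dots,x_i\}$, and put $x_{i+1}=\omega_{t_{i+1}}$. Then $|x_i|\leq4R(i-1)$, so $t_1,\dots,t_{j+1}$ exist, and $t_{i+1}\geq t_i+4R$. The set $\{x_1,\dots,x_j\}$ is connected in the graph that joins sites at distance $4R$. There are therefore at most $(e(8R+1)^d)^j\leq e^{j\eps R}$ possibilities for this set.

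For $i\leq j$, call $\omega[t_i,t_i+R+2]$ the \emph{piece} at $x_i$. Let $y_i$ be its endpoint, and let $\gamma_i=\omega[t_i+1,t_i+R+1]$ be its interior. Distinct pieces are at distance at least $R$ from each other. Put $k=\sum_in(\gamma_i)$.

Now fix the pieces, but not the order in which they are visited. The rest of $\omega$ consists of $j$ walks. They pair up the points $x_2,\dots,x_j,y_1,\dots,y_j,x$, or in the second version the same points without $x$, with one free end. Together with the pieces they determine $\omega$. Discard the visit at time $0$, using \eqref{eq:mono}. Then \eqref{eq:corr} bounds the sum over these $j$ walks, in all possible orders, by $Z(k)/Z(0)$ times the $\av{\cdot}_k$-expectation of a product of at most $2j$ spin components. That expectation is at most $N^j$.

The function $k'=k\wedge(\tau+1)$ satisfies the hypotheses of \eqref{eq:upper}, and $U(k')$ is the sum of the contributions of the separate pieces. By \eqref{eq:mono}, \eqref{eq:upper} and Lemma~\ref{lem:memory},
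\[
 \frac{Z(k)}{Z(0)}\leq\frac{Z(k')}{Z(0)}\leq\prod_{i=1}^jw(\gamma_i)\,e^{C\bad(\gamma_i)+C\eps R}.
\]
We sum over each $\gamma_i$ with Lemma~\ref{lem:sum}. The first and last steps of each piece contribute $J^2\leq4$. This proves \eqref{eq:Sigma}.

If $J_*-J$ exceeds a sufficiently large multiple of $\eps$, then \eqref{eq:slope} gives $\Sigma_j\leq e^{-jR(J_*-J)/4}$. Taking $h=0$ and $j=\lfloor|x|/4R\rfloor$ gives the bound on $G_L(x)$, which is trivial when $j=0$. For $0<h\leq\eps$ we expand $\av{S_0^1}_{J,h}$ by \eqref{eq:corr} and split according to whether the walk reaches distance $4Rj$:
\[
 \av{S_0^1}_{J,h}\leq\Sigma_j+h\sum_{|x|<4Rj}\av{S_0^1S_x^1}_{J,h}\leq e^{-jR(J_*-J)/4}+hN(8Rj)^d .
\]
Letting $L\to\infty$, then $h\downarrow0$, and then $j\to\infty$ shows that $m^*=0$. This proves (i).

\smallskip\noindent\emph{The expansion.}
We have shown that $J_c^\pm=J_*(s)+O(s^{M+1})$. The left side does not involve $M$. Hence, for $j\leq M$, the coefficient of $s^j$ in $1/J_*(s)$ does not depend on $M$, and we call it $-a_j$. This gives \eqref{eq:main}. It also gives $J_M=J_*+O(\eps)$, so we may replace $J_*$ by $J_M$ above. The values of $a_1$ and $a_2$ are computed in Appendix~\ref{app:first}.
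\end{proof}

\subsection{Bounds on the Density of Long Strands}\label{sec:long}
Let $b_x$ be the number of visits to $x$ by the long strands of a configuration, and let $n_x$ be the number of visits by all its strands.

\begin{lemma}\label{lem:density}
For all $k$ and $x$,
\begin{equation}\label{eq:dens1}
 E_k[b_x]\leq C\big(\av{\psi_x^2}_k+h\big).
\end{equation}
If $k\leq\tau+1$, then also
\begin{equation}\label{eq:dens2}
 \av{\psi_x^2}_k\leq C(\log d)^{K+1}P_k(b_x\geq1)+C\eps.
\end{equation}
\end{lemma}

\begin{proof}
A \emph{marked strand} $\omega$ is either a long loop rooted at $x$, with weight $\lambda_x(\omega)=\frac N2t^{|\omega|}$, or an arc with a distinguished visit to $x$, with weight $\lambda_x(\omega)=\frac{h^2}2t^{|\omega|}$. Singling out one visit to $x$ in \eqref{eq:Z} gives, for every function $f\geq0$,
\begin{equation}\label{eq:palm}
 Z(k)\,E_k[b_xf(n)]=\sum_{\omega\text{ marked}}\lambda_x(\omega)\sum_{\cL}\lambda(\cL)\,f\big(n(\omega)+n(\cL)\big)\prod_zg\big(k_z+n_z(\omega)+n_z(\cL)\big).
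\end{equation}
Call a marked strand \emph{deep} if it is a loop, or if it is an arc with at least $K/2$ steps on each side of the mark. Next expand
\[
 \av{\psi_x^2}_k=\sum_{y,y'}D^{K/2}(x,y)D^{K/2}(x,y')\av{S_y^1S_{y'}^1}_k,
\]
writing each factor $D^{K/2}$ as a sum over walks and using \eqref{eq:corr}. Cutting a deep marked strand $K/2$ steps on either side of its mark is a bijection onto the terms of this expansion.

The bijection changes the weight $\lambda_x$ by a factor between $c$ and $C$. It removes $K-1$ visits, all in $B(x,K)$. Removing a visit to $z$ multiplies the product of the $g$'s by a factor between $1$ and $1+2k_z+2n_z$. Consequently the deep strands contribute at most $C\av{\psi_x^2}_k$ to $E_k[b_x]$, and
\begin{equation}\label{eq:surgery}
 \av{\psi_x^2}_k\leq C\,E_k\Big[b_x\max_{z\in B(x,K)}(1+2k_z+2n_z)^K\Big].
\end{equation}

A marked strand that is not deep is an arc with a side of fewer than $K/2$ steps. Discard the visits of that side other than the mark, by \eqref{eq:mono}, and sum over both sides. These strands contribute at most $Ch\av{S_x^1}_k\leq Ch$. This proves \eqref{eq:dens1}.

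To prove \eqref{eq:dens2}, multiply the field at $z$ and the couplings on all edges at $z$ by $\theta\geq1$. This multiplies the weight of a configuration by $\theta^{2n_z}$, so
\[
 E_k[\theta^{2n_z}]=\Big\langle\exp\big\{(\theta-1)\big(JS_z\cdot(DS)_z+hS_z^1\big)\big\}\Big\rangle_k\leq e^{C\theta}.
\]
With $\theta$ a sufficiently large constant this gives $E_k[n_z^{K+1};\,n_z>\log d]\leq C\eps d^{-K}$. The ball $B(x,K)$ has at most $Cd^K$ sites, and $b_x\leq n_x$. Hence the event that $n_z>\log d$ for some $z$ in this ball contributes at most $C\eps$ to \eqref{eq:surgery}. Off this event, the integrand is at most $C(\log d)^{K+1}\mathbf 1_{\{b_x\geq1\}}$.
\end{proof}

\subsection{Lower Bound on the Walk Weights}\label{sec:lower}
Summing first over the short loops in \eqref{eq:Z} gives
\[
 Z(k)=\sum_{\cL\text{ of long strands}}\lambda(\cL)\,e^{F(k+n(\cL))}.
\]
Hence $Z(k)/Z(0)=E_0[e^{F(k+b)-F(b)}]$ and $Z(0)/Z(k)=E_k[e^{F(b)-F(k+b)}]$. Define
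\[
 \Delta=F(k+b)-F(b)-F(k)+F(0).
\]
Jensen's inequality, applied to each of the two identities, yields
\begin{equation}\label{eq:jensen}
 E_0[\Delta]\leq\log\frac{Z(k)}{Z(0)}-\big(F(k)-F(0)\big)\leq E_k[\Delta].
\end{equation}

We evaluate $\Delta$ with Lemma~\ref{lem:cluster}. The contribution of a site $x$ is
\[
 \log\frac{g(k_x+b_x)}{g(k_x)g(b_x)}=\sum_{i=0}^{b_x-1}\log\frac{N+2i}{N+2k_x+2i}.
\]
This is at least $-2k_xb_x/N$. If $k_x,b_x\geq1$, it is at most $-\log(1+2/N)$. A cluster contributes only if it meets both $A$ and the support of $b$, and then it contributes at most $4\bar\phi(\cC)$ in absolute value. Put $\kappa(y)=4\sum_{\cC\ni0,y}\bar\phi(\cC)$. By \eqref{eq:cluster},
\begin{equation}\label{eq:kappa}
 \sum_y(1+|y|^2)\,\kappa(y)\leq Cd^{-1/2},
\end{equation}
and we obtain
\begin{align}
 \Delta&\geq-\frac2N\sum_xk_xb_x-\sum_{x\in A}\sum_y\kappa(y)\,b_{x+y},\label{eq:Dlow}\\
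 \Delta&\leq-c\sum_{x\in A}\mathbf 1_{\{b_x\geq1\}}+\sum_{x\in A}\sum_y\kappa(y)\,b_{x+y}.\label{eq:Dup}
\end{align}

\begin{proof}[Proof of \eqref{eq:lower}]
For $h=0$, \eqref{eq:dens1} and Lemma~\ref{lem:IR} give $E_0[b_x]\leq C(m_L^2+\eps)$ for every $x$. Insert this in \eqref{eq:Dlow}, and use \eqref{eq:jensen} and \eqref{eq:FU}.
\end{proof}

\subsection{Upper Bound on the Walk Weights}\label{sec:upper}
The upper bound in \eqref{eq:jensen} involves the measure $\av{\cdot}_k$, which need not be reflection positive. The next lemma shows that $\psi$ is nevertheless almost constant near $A$ under this measure. It concerns only differences of $\psi$, so the magnetisation does not enter.

\begin{lemma}\label{lem:gradient}
Under the hypotheses of \eqref{eq:upper}, for every $y\in\Lambda$,
\[
 \sum_{x\in A}\av{(\psi_x-\psi_{x+y})^2}_k\leq C\eps|y|^2|A|.
\]
\end{lemma}

\begin{proof}
Let $y\neq0$. Put $\sigma^2=\eps|y|^2$ and $X_x=\psi_x-\psi_{x+y}$ for $x\in A$. For $\zeta\in\R^A$ we have $\zeta\cdot X=\sum_zf_zS_z^1$, where $f$ has sum zero and
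\[
 |\hat f(\xi)|^2=|\hat\zeta(\xi)|^2\,|1-e^{i\xi\cdot y}|^2\,\hat D(\xi)^K .
\]
Also $|1-e^{i\xi\cdot y}|^2\leq|y|^2\max_j|1-e^{i\xi_j}|^2\leq2d|y|^2(1-\hat D(\xi))$. Using \eqref{eq:Dj}, the hypothesis on $A$ and \eqref{eq:param}, we get
\[
 \frac1J\big(f,(1-D)^{-1}f\big)\leq4d|y|^2(\zeta,D^K\zeta)\leq Cd|y|^2Rd^{-K/2}\|\zeta\|_2^2\leq\sigma^2\|\zeta\|_2^2 .
\]
Theorem~\ref{thm:GD} therefore gives $\av{e^{\zeta\cdot X}}_0\leq e^{\sigma^2\|\zeta\|_2^2/2}$. Averaging over a centred Gaussian $\zeta$ with covariance $(2\sigma^2)^{-1}I$ shows that
\begin{equation}\label{eq:subG}
 \Big\langle e^{\|X\|_2^2/(4\sigma^2)}\Big\rangle_0\leq2^{|A|/2}.
\end{equation}

Let $\tilde X$ be obtained from $X$ by replacing the spins in $A$ with zero. By \eqref{eq:Dj} and the hypothesis on $A$,
\[
 |X_x-\tilde X_x|\leq CRd^{-K/4}\leq\sigma .
\]
The terms of $H$ that involve a spin in $A$ have total absolute value at most $C|A|$. Hence the law of the spins outside $A$ under $\av{\cdot}_k$ has density at most $e^{C|A|}$ with respect to their law under $\av{\cdot}_0$. Since $\tilde X$ depends only on those spins, Jensen's inequality and \eqref{eq:subG} give
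\[
 \frac{\av{\|\tilde X\|_2^2}_k}{8\sigma^2}
 \leq\log\Big\langle e^{\|\tilde X\|_2^2/(8\sigma^2)}\Big\rangle_k
 \leq C|A|+\log\Big\langle e^{\|X\|_2^2/(4\sigma^2)}\Big\rangle_0\leq C|A|.
\]
Finally, $\|X\|_2^2\leq2\|\tilde X\|_2^2+2\sigma^2|A|$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:upper}]
We use \eqref{eq:dens1} and the inequality $\psi_{x+y}^2\leq2\psi_x^2+2(\psi_x-\psi_{x+y})^2$, then Lemma~\ref{lem:gradient} and \eqref{eq:kappa}, and then \eqref{eq:dens2}. This gives
\begin{align*}
 \sum_{x\in A}\sum_y\kappa(y)E_k[b_{x+y}]
 &\leq Cd^{-1/2}\sum_{x\in A}\av{\psi_x^2}_k+C\eps|A|\\
 &\leq Cd^{-1/2}(\log d)^{K+1}\sum_{x\in A}P_k(b_x\geq1)+C\eps|A|.
\end{align*}
For large $d$ the factor $Cd^{-1/2}(\log d)^{K+1}$ is smaller than the constant $c$ in \eqref{eq:Dup}. Hence $E_k[\Delta]\leq C\eps|A|$. The claim follows from \eqref{eq:jensen} and \eqref{eq:FU}.
\end{proof}

\appendix
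\section{Calculation of the Coefficients}
Throughout the appendix $h=0$. The error terms are for fixed walk length $n$ as $d\to\infty$.

\subsection{The First Two Coefficients}\label{app:first}
Let $\mathsf E$ denote expectation over an $n$-step simple random walk. By \eqref{eq:transfer}, $n^{-1}\log\mathsf E[w]\to\log\nu$ as $n\to\infty$, uniformly for small complex $s$. We can therefore read off the Taylor coefficients of $\log\nu$ from the terms of $\log\mathsf E[w]$ that are linear in $n$. By Lemma~\ref{lem:memory} and \eqref{eq:Dj}, $\mathsf E[w]=\mathsf E[e^{U(n(\omega))}]+O(s^3)$.

Put $r_x=N/(N+2k_x)$, and let $V_x$ be the variance of $|S|^2$ under $\rho_{k_x}$. The cluster sum in $U(k)$ is the Taylor polynomial in $J$, of degree less than $K$, of $\log(Z(k)/Z(0))-\sum_x\log g(k_x)$. Terms of degree at least six contribute $O(s^3)$, as does an edge used four times. The remaining terms are a doubled edge, a square, and two adjacent doubled edges. Thus
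\[
 U(k)=\sum_x\log g(k_x)+\frac N2t^2\sum_{\{x,y\}:\,x\sim y}(r_xr_y-1)+Nt^4\sum_{\square}\Big(\prod_{x\in\square}r_x-1\Big)+\frac{t^4}4\sum_y\sum_{\{x,z\}}r_xr_zV_y+O(s^3),
\]
where $\{x,z\}$ runs over pairs of distinct neighbours of $y$. Each site lies in $\Omega(\Omega-2)/2$ squares. Hence
\begin{multline*}
 U(k)=\sum_x\Big[\log g(k_x)-\frac N2\big(J^2s+J^4s^2\big)(1-r_x)+\frac18J^4s^2V_x\Big]\\
 +\frac N2J^2s^2\sum_{\{x,y\}:\,x\sim y}(1-r_x)(1-r_y)+O(s^3).
\end{multline*}
Write
\[
 \alpha=\frac N{N+2},\qquad V=\frac{4N^3}{(N+2)^2(N+4)},\qquad \gamma=\frac{4N}{(N+2)(N+4)}.
\]
A site with $k_x=1$ has $r_x=\alpha$ and $V_x=V$. With probability $1-O(s)$ all steps of the walk use different coordinates. For such a walk, the contribution to $U$ per step is
\[
 \Psi=-\alpha J^2s+\Big(\alpha(1-\alpha)J^2-\alpha J^4+\tfrac18VJ^4\Big)s^2 .
\]
Relative to this, a site visited twice carries the factor $g_2=\alpha(1+\gamma J^2s)+O(s^2)$. A site visited three times carries the factor $g(3)+O(s)$.

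The indicators of immediate reversals are independent and have mean $s$. If these were the only returns, the repeated sites would contribute $1-(1-g_2)s$ per step. Up to events of probability $O(s^3)$, the other returns come from three patterns of consecutive steps, with $e\perp f$:
\[
 (e,f,-e,-f),\qquad(e,f,-f,-e),\qquad(e,-e,f,-f).
\]
Each has probability $s^2+O(s^3)$. To leading order their true factors are $\alpha$, $\alpha^2$ and $g(3)$, whereas counting reversals alone gives $1$, $\alpha$ and $\alpha^2$. The differences sum to $g(3)-1$. Hence
\[
 \log\nu=\Psi-(1-\alpha)s+\Big(\alpha\gamma J^2+g(3)-1-\tfrac12(1-\alpha)^2\Big)s^2+O(s^3).
\]
A direct check gives $\alpha\gamma+g(3)+\frac18V=\frac32\alpha^2$. For $J=1+O(s)$ we therefore have
\[
 \log\nu=-(1-\alpha+\alpha J^2)\,s+\big(\alpha-\tfrac32\big)s^2+O(s^3).
\]
Solving \eqref{eq:critical} gives $\log J_*=s+(\frac32+\alpha)s^2+O(s^3)$. Equivalently $1/J_*=1-s-(1+\alpha)s^2+O(s^3)$, so $a_1=1$ and $a_2=1+\alpha$.

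\subsection{The High-Temperature Series}

\begin{proof}[Proof of Theorem~\ref{thm:series}]
Take $M\geq j$. By \eqref{eq:corr}, $\sum_xG_L(x)=\sum_\omega t^{|\omega|}Z(n(\omega))/Z(0)$. As a formal power series in $J$, the logarithm of the ratio is given by the cluster expansion of Lemma~\ref{lem:cluster}, with loops of all lengths allowed. The orbit count after \eqref{eq:incr} shows that $\chi_n$ is a polynomial in $s$. It also shows that clusters of length at least $K$ contribute $O(s^{K/2})$ to $\chi_n$. Walks with a bad time contribute $O(s^K)$, by \eqref{eq:Dj}. By Lemma~\ref{lem:memory}, it follows that $\chi_n=\tilde\chi_n+O(s^{M+1})$, where $\tilde\chi_n$ is the coefficient of $J^n$ in
\[
 \tilde\chi(J,s)=\sum_\omega t^{|\omega|}w(\omega)=u_0\,\big((I-J\Q(J,s))^{-1}\mathbf 1\big)(o).
\]
Both $\chi_n$ and $\tilde\chi_n$ are polynomials in $s$, so they agree up to order $s^M$.

At $s=0$ we have $\det(I-J\Q)=1-J$ and $\tilde\chi=1/(1-J)$. By Rouch\'e's theorem, for small complex $s$ the only pole of $\tilde\chi$ in $|J|\leq3$ is a simple pole at $J_*(s)$. Hence
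\[
 \tilde\chi_n=a(s)J_*(s)^{-n}+O(3^{-n})
\]
uniformly in small $|s|$, where $a$ is analytic and $a(0)=1$. Thus $\tilde\chi_{n+1}/\tilde\chi_n\to1/J_*(s)$ uniformly near $s=0$, and the Taylor coefficients converge. For $j\leq M$ the coefficient of $s^j$ in the limit is $-a_j$.
\end{proof}

\end{document}
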